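\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\clip}{\mathsf{clip}}
\DeclareMathOperator*{\avg}{\mathsf{avg}}

\title{Unsatisfiable trees and the optimal error of private orthogonal range counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in every fixed dimension $d$, the order of the least error with which the numbers of data points in all axis-parallel boxes of $[n]^d$ can be released under differential privacy.
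The maximum error is of order $(\log n)^{d+1}/\eps$ under pure privacy.
Under approximate privacy it is of order $(\log n)^{d+1/2}\sqrt{\log(\eps/\delta)}/\eps$, until this reaches the pure rate.
The lower bounds adapt Kunisky's argument that Haar matrices are unsatisfiable, which makes the contributions of all levels of a tree add up without cancellation.
The pure upper bound improves on the tree mechanism for every $d \geq 2$, using noise that is exactly private and yet equals a subgaussian vector outside a rare event.
We also find the optimal mean squared error and, under pure privacy, the optimal dependence on the number of data points.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{database} on the grid $[n]^d$ is a vector $x$ of non-negative integers recording how many points lie at each location.
Its \emph{range counts} are
\begin{equation}
(Ax)(q) := \sum_{u \leq q} x_u, \qquad q \in [n]^d,
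\end{equation}
where $u \leq q$ is meant coordinatewise.
The count of any axis-parallel box is a signed sum of at most $2^d$ of these.
A randomized map $\cM$, or \emph{mechanism}, is \emph{$(\eps,\delta)$-differentially private} \cite{DMNS06,DR14} if
\[
\PP[\cM(x) \in E] \leq e^{\eps}\,\PP[\cM(x') \in E] + \delta
\]
for all events $E$ and all $x, x'$ that differ by adding or removing one point.
Privacy is \emph{pure} if $\delta = 0$ and \emph{approximate} otherwise.
The problem of private orthogonal range counting is to find the orders of
\begin{align}
\opt_\infty(n,\eps,\delta) &:= \inf_{\cM} \sup_x \, \EE\,\|\cM(x) - Ax\|_\infty, \\
\opt_2(n,\eps,\delta) &:= \inf_{\cM} \sup_x \, \big(n^{-d}\,\EE\,\|\cM(x) - Ax\|_2^2\big)^{1/2},
\end{align}
where $\cM$ ranges over the $(\eps,\delta)$-differentially private mechanisms.

The standard upper bounds come from adding noise to the counts of dyadic boxes \cite{DNPR10,CSS11}.
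For constant $\eps$, Laplace noise gives $\opt_\infty = O((\log n)^{(3d+1)/2})$ under pure privacy, and Gaussian noise gives $O((\log n)^{d+1/2}\sqrt{\log(1/\delta)})$ under approximate privacy.
General geometric mechanisms \cite{HT10,BDKT12,NTZ13} are optimal only up to polylogarithmic factors, which is too coarse to identify the exponent.

Muthukrishnan and Nikolov \cite{MN12} derived lower bounds from hereditary discrepancy, and Nikolov \cite[Section 2.3]{Nik17} recorded the resulting gap between the exponents $d-1$ and $d+1/2$.
The discrepancy of boxes has now been found to have order $(\log n)^{d-1/2}$ \cite{Nik17,Wei26,Wen26,Lei26}, so that method cannot close the gap.
Lower bounds through factorization norms \cite{MNT20,ENU20} reach $(\log n)^d$, the best we know of for $d \geq 2$.
For $d = 1$, where the problem is that of continual counting, recent preprints show that the tree mechanism is optimal under approximate \cite{BL26} and pure \cite{HL26} privacy.\footnote{We quote these two preprints from memory, and none of our proofs depends on them. Our arguments cover $d = 1$ as well, but we claim no novelty there.}

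Our main result settles the problem in all dimensions, for pure and approximate privacy together.

\begin{theorem}\label{thm:main}
For each $d \geq 1$ there are $n_0$ and $\delta_0 > 0$ with the following property.
Let $n \geq n_0$, $0 < \eps \leq 1$ and $0 \leq \delta \leq \delta_0\eps$, and put $\Lambda := \min\{\log n, \log(\eps/\delta)\}$.
Then
\[
\opt_\infty(n,\eps,\delta) \asymp \frac{(\log n)^{d+1/2}\sqrt{\Lambda}}{\eps},
\qquad
\opt_2(n,\eps,\delta) \asymp \frac{(\log n)^{d}\sqrt{\Lambda}}{\eps}.
\]
In particular, $\opt_\infty(n,\eps,0) \asymp (\log n)^{d+1}/\eps$.
\end{theorem}

\noindent
Thus the Gaussian tree mechanism is optimal whenever $\delta/\eps$ is at least an inverse power of $n$, while the Laplace tree mechanism is not optimal in any dimension $d \geq 2$.

The lower bounds rest on an idea from Kunisky's work on the Koml\'os constant \cite{Kun23}, which we put in a suitable form in Section~\ref{sec:trees}.
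It shows that the supremum of a function on the leaves of a tree is at least the \emph{sum}, over the levels, of the typical size of certain local differences.
In Section~\ref{sec:lower} we show that privacy forces these differences to be large.
In Section~\ref{sec:upper} we give the matching mechanisms.
There we also treat small databases on large grids, for which Dwork, Naor, Reingold and Rothblum \cite{DNRR15} obtained error $O((\log n + (\log N)^{O(d)})/\eps)$ with $N$ points, and we find the correct exponent.

\subsection{Notation}

The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide positive constants that depend only on $d$.
Logarithms are natural, and $\log(\eps/0) = \infty$.
We write $\avg$ for the uniform average over a finite set, $e_u$ for the database with one point at $u$, and $\clip_\tau(t) := \max\{-\tau, \min\{\tau, t\}\}$.
We split a location as $u = (u_1, v)$ and a query as $q = (q_1, y)$, with $v, y \in [n]^{d-1}$.
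When $d = 1$, the set $[n]^{d-1}$ is a single point and empty products equal $1$.

\section{Unsatisfiable trees with real amplitudes}
\label{sec:trees}

Label the internal vertices of a complete binary tree of depth $k$ with signs.
At each leaf, let $f$ be the sum of the labels above it, each negated if the path to the leaf turns right there.
The root mean square of $f$ is $\sqrt{k}$.
But, whatever the labels, the walk that always makes the next term positive reaches a leaf where $f = k$.
This is the unsatisfiability of the Haar matrix in \cite{Kun23}.

We want the same gain of $\sqrt{k}$ when $f$ is the noise added by a mechanism.
Now the amplitudes vary from vertex to vertex, and the greedy walk might be led into a subtree where they vanish.
The remedy is to measure the increments from the midpoint of the range of $f$ on each subtree.
A similar oscillation potential is used by Wei for Tusn\'ady's problem in the plane \cite{Wei26} and, as we recall it, by Bairaktari and Larsen for continual counting \cite{BL26}.

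\subsection{Centers and bends}

In this section and the next, $n = 5^k$ with $k \geq 1$ unless stated otherwise.
Let $\cI_j$ be the partition of $[n]$ into $5^j$ intervals of equal length.
These intervals form a tree, in which each $I \in \cI_j$ with $j < k$ is \emph{internal} and has children $I_1, \dots, I_5$, listed from left to right.

\begin{definition}
For $f: [n] \to \RR$, the \emph{center} $c(I)$ of $f$ on $I$ is given by one of two rules: the \emph{midrange} $\frac12(\max_I f + \min_I f)$ or the \emph{mean} $\avg_I f$.
The \emph{bend} of $f$ at an internal vertex $I$ is
\[
D_I f := c(I_1) - 2c(I_3) + c(I_5).
\]
\end{definition}

\begin{proposition}\label{prop:tree}
For every $f: [n] \to \RR$,
\begin{align}
\|f\|_\infty &\geq \frac{1}{10}\sum_{j=0}^{k-1} \avg_{I \in \cI_j} |D_I f| && \text{under the midrange rule,} \label{eq:l1}\\
\avg_{[n]} f^2 &\geq \frac{1}{30}\sum_{j=0}^{k-1} \avg_{I \in \cI_j} (D_I f)^2 && \text{under the mean rule.} \label{eq:l2}
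\end{align}
\end{proposition}

\begin{proof}
Use the midrange rule and let $r(I) := \frac12(\max_I f - \min_I f)$.
For a child $J$ of $I$, compare the maxima on $I$ and $J$ if $c(J) \geq c(I)$, and the minima otherwise.
In both cases,
\begin{equation}\label{eq:walk}
r(I) \geq r(J) + |c(J) - c(I)|.
\end{equation}
The coefficients of $D_I$ sum to zero, so $|D_I f| \leq 2\sum_i |c(I_i) - c(I)|$.
Averaging \eqref{eq:walk} over the five children gives $r(I) \geq \avg_i r(I_i) + |D_I f|/10$.
Iterating from the root, where $r \leq \|f\|_\infty$, proves \eqref{eq:l1}.

Under the mean rule, the centers along a uniformly random path form a martingale.
Hence $\avg f^2 \geq \sum_j \avg_{I \in \cI_j}\avg_i (c(I_i) - c(I))^2$.
By Cauchy--Schwarz, $(D_I f)^2 \leq 6\sum_i (c(I_i) - c(I))^2$, which proves \eqref{eq:l2}.
\end{proof}

\begin{example}
Inequality \eqref{eq:walk} holds in any tree.
For the signed binary tree above, unsatisfiability says that both extreme values are attained in every subtree.
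The midranges are then the partial sums of the labels, every increment has size $1$, and \eqref{eq:walk} returns $\|f\|_\infty \geq k$.
\end{example}

\subsection{The effect of one point}

The midrange is not linear in $f$.
We use five children so that the bend still responds exactly linearly to a new point in the second or fourth child.
Let $\psi_I: [n] \to \{-1,0,1\}$ equal $-1$ on $I_2$, $+1$ on $I_4$, and $0$ elsewhere.

\begin{proposition}\label{prop:step}
Under either rule, if $\psi_I(a) \neq 0$ and $t \in \RR$, then
\[
D_I\big(f + t\,\one_{\{a,\dots,n\}}\big) = D_I f + t\,\psi_I(a).
\]
\end{proposition}

\begin{proof}
Adding a constant to $f$ on an interval adds that constant to the center.
If $a \in I_2$, then $c(I_3)$ and $c(I_5)$ increase by $t$ and $c(I_1)$ is unchanged.
If $a \in I_4$, then of these three only $c(I_5)$ changes, again by $t$.
\end{proof}

\begin{proposition}\label{prop:azuma}
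Let $b_I$ be numbers indexed by the internal vertices, with $|b_I| \leq b$, and let $a$ be uniform in $[n]$.
For $s > 0$, each of the events $\pm\sum_I \psi_I(a) b_I \geq s$ has probability at most $\exp(-s^2/(2kb^2))$.
\end{proposition}

\begin{proof}
Only the $k$ internal vertices containing $a$ contribute.
As we reveal the path to $a$, their terms form martingale differences bounded by $b$, because $\psi_I$ has mean zero on $I$.
The Azuma--Hoeffding inequality applies.
\end{proof}

\section{Application to private range counting}
\label{sec:lower}

We apply Proposition~\ref{prop:tree} along the first coordinate.
Fix either center rule, and for $F: [n]^d \to \RR$ write $D_I F(y) := D_I(F(\cdot, y))$.
We will show that, if most bends of the noise are small, then the output reveals whether extra points were placed at a random location.
This is a tracing attack in the sense of \cite{DSSUV15}, with group privacy supplying the dependence on $\delta$ as in \cite{SU16}.

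A lower bound on the mean square of the bends would not suffice for \eqref{eq:l1}, since it might be due to a few values of $y$.
We need a constant \emph{fraction} of the bends to be large, and so our test truncates them.

\subsection{A test for one location}

To handle the remaining coordinates we use the Hilbert kernel, the classical certificate that triangular matrices have large factorization norm \cite{KP70}.
For $v, y \in [n]^{d-1}$, let
\[
H(v,y) := \prod_{i=1}^{d-1} \frac{1}{y_i - v_i},
\]
with $H(v,y) := 0$ if $y_i = v_i$ for some $i$.
Put $(Hg)(v) := \sum_y H(v,y) g(y)$.
Hilbert's inequality \cite[Theorem 294]{HLP52} states that the matrix with entries $1/(y-v)$ off the diagonal and $0$ on it has operator norm at most $\pi$.
Taking tensor powers,
\begin{equation}\label{eq:hilbert}
\|Hg\|_2 \leq \pi^{d-1}\|g\|_2.
\end{equation}
Let $h := \sum_{i=1}^n 1/i$, which exceeds $2$, and let $\eta := 2^{1-d}$.
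We have $H(v,y) \geq 0$ whenever $v \leq y$, and
\begin{equation}\label{eq:sums}
\sum_{y \geq v} H(v,y) \leq h^{d-1}, \qquad
w(y) := \sum_{v \leq y} H(v,y) \leq h^{d-1}, \qquad
\avg_y w(y) \geq \eta h^{d-1}.
\end{equation}
The last bound holds because $\frac1n\sum_{i=1}^{n-1}\frac{n-i}{i} = h - 1 \geq h/2$.

\begin{definition}
Given $\tau > 0$, let $\tau' := C_1\tau$, where $C_1 := 4\pi^{d-1}/\sqrt{\eta}$.
For $F: [n]^d \to \RR$ and $u = (u_1,v)$, define
\begin{align*}
g_I(y) &:= \clip_\tau\big(D_I F(y)\big), \\
T_u(F) &:= \sum_{I \text{ internal}} \psi_I(u_1)\,\clip_{\tau'}\big((Hg_I)(v)\big), \\
\rho(F) &:= \frac1k\sum_{j=0}^{k-1}\avg_{I \in \cI_j}\avg_y \one\big[\,|D_I F(y)| > \tau/2\,\big].
\end{align*}
\end{definition}

\noindent
So $\rho(F)$ is the fraction of large bends.
For any fixed $F$ and uniformly random $u$, Proposition~\ref{prop:azuma}, applied conditionally on $v$, gives
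\begin{equation}\label{eq:null}
\PP\big[\pm T_u(F) \geq s\big] \leq \exp\Big(-\frac{s^2}{2k\tau'^2}\Big).
\end{equation}
On the other hand, the test responds strongly to points added at $u$, unless many bends are large.

\begin{lemma}\label{lem:response}
Let $m$ be a positive integer such that $G := mh^{d-1} \leq \tau/2$.
Let $R_u(F) := T_u(F + mAe_u) - T_u(F)$.
Then $0 \leq R_u(F) \leq kG$ for all $u$, and
\[
\avg_u R_u(F) \geq \frac25\,kG\Big(\frac{3\eta}{4} - \rho(F)\Big).
\]
\end{lemma}

\begin{proof}
Only the vertices $I$ with $\psi := \psi_I(u_1) \neq 0$ contribute, and there are at most $k$ of them.
Fix one.
Since $(Ae_u)(q_1,y) = \one[q_1 \geq u_1]\,\one[y \geq v]$, Proposition~\ref{prop:step} gives
\[
D_I(F + mAe_u)(y) = D_I F(y) + m\psi\,\one[y \geq v].
\]
Clipping is non-decreasing and $1$-Lipschitz.
Thus $g_I(y)$ changes by $\psi\gamma(y)\one[y \geq v]$ for some $\gamma(y) \in [0,m]$.
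Moreover, since $m \leq \tau/2$, we have $\gamma(y) = m$ whenever $|D_I F(y)| \leq \tau/2$.
Consequently $(Hg_I)(v)$ changes by $\psi\Gamma$, where, by \eqref{eq:sums},
\[
\Gamma := \sum_{y \geq v} H(v,y)\gamma(y) \in [0,G].
\]
The term of $T_u$ indexed by $I$ therefore increases by an amount in $[0,\Gamma]$, which proves the first claim.

As $G \leq \tau'/2$, that amount is exactly $\Gamma$ if $|(Hg_I)(v)| \leq \tau'/2$, where $g_I$ is computed from $F$.
So in all cases it is at least
\begin{equation}\label{eq:term}
m\sum_{y \geq v} H(v,y)\,\one\big[\,|D_I F(y)| \leq \tau/2\,\big] \;-\; G\,\one\big[\,|(Hg_I)(v)| > \tau'/2\,\big].
\end{equation}
This expression depends on $I$ and $v$ but not on $u_1$.
We average it over $v$.
Write $\rho_I := \avg_y \one[\,|D_I F(y)| > \tau/2\,]$.
By \eqref{eq:sums}, the first part has average
\[
m\avg_y w(y)\,\one\big[\,|D_I F(y)| \leq \tau/2\,\big] \geq G(\eta - \rho_I).
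\]
By \eqref{eq:hilbert} and Chebyshev's inequality, the indicator in the second part has average at most $4\pi^{2(d-1)}\tau^2/\tau'^2 = \eta/4$.
Hence \eqref{eq:term} has average at least $G(3\eta/4 - \rho_I)$.

Finally, for uniform $u_1$ and each $j < k$, the vertex $I \in \cI_j$ containing $u_1$ is uniform.
Conditionally on it, $\psi_I(u_1) \neq 0$ with probability $2/5$.
Summing over $j$ proves the second claim.
\end{proof}

\subsection{Private noise has large bends}

A mechanism may adapt its noise to the database.
As in \cite{BDKT12,ENU20}, we neutralize this by drawing the database from a distribution that is nearly invariant under translation.
Let $\theta := \eta/(40C_1)$, and note that $50/\eta$ is an integer.

\begin{lemma}\label{lem:bends}
Let $\cM$ be $(\eps,\delta)$-differentially private, and let $m$ be a positive integer such that $L := \eps m$ satisfies
\begin{equation}\label{eq:L}
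\log\frac{50}{\eta} \leq L \leq \min\Big\{\frac{\theta^2 k}{4},\ \frac12\log\frac{\eps}{\delta}\Big\}.
\end{equation}
Let $x$ have independent entries, uniform on $\{0, m, 2m, \dots, (50/\eta - 1)m\}$, and let $Z := \cM(x) - Ax$.
Then, under either center rule,
\[
\EE\,\rho(Z) > \frac{\eta}{4} \qquad \text{for} \qquad \tau := \frac{\theta h^{d-1}\sqrt{kL}}{\eps}.
\]
\end{lemma}

\begin{proof}
With $G = mh^{d-1}$ we have $\tau = \theta G\sqrt{k/L}$, so $G \leq \tau/2$ by \eqref{eq:L}.
Also $\tau' = \eta G\sqrt{k/L}/40$.
Let $s := \eta kG/20$, for which the right side of \eqref{eq:null} equals $e^{-2L}$.
Let $u$ be uniform and independent of $x$ and of the randomness of $\cM$.
We estimate in two ways the probability
\[
p := \PP\big[\,T_u(\cM(x + me_u) - Ax) \geq s\,\big].
\]

First fix $x$ and $u$.
Applying the definition of privacy $m$ times, for any event $E$,
\[
\PP[\cM(x + me_u) \in E] \leq e^{L}\,\PP[\cM(x) \in E] + \delta\,\frac{e^{L} - 1}{e^\eps - 1} \leq e^L\Big(\PP[\cM(x) \in E] + \frac{\delta}{\eps}\Big).
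\]
Take $E$ to be the set of outputs $o$ with $T_u(o - Ax) \geq s$, and average over $x$ and $u$.
Since $Z$ is independent of $u$, \eqref{eq:null} and \eqref{eq:L} give
\begin{equation}\label{eq:p-upper}
p \leq e^L\big(e^{-2L} + e^{-2L}\big) \leq \frac{2\eta}{50}.
\end{equation}

Now suppose that $\EE\,\rho(Z) \leq \eta/4$.
With $x' := x + me_u$, the argument of $T_u$ in the definition of $p$ is $(\cM(x') - Ax') + mAe_u$.
The pairs $(u,x')$ and $(u,x)$ have laws at total variation distance $\eta/50$.
Therefore
\begin{align*}
p &\geq \PP\big[T_u(Z + mAe_u) \geq s\big] - \frac{\eta}{50} \\
&\geq \PP\big[R_u(Z) \geq 2s\big] - \PP\big[T_u(Z) \leq -s\big] - \frac{\eta}{50}.
\end{align*}
By Lemma~\ref{lem:response}, $R_u(Z)$ lies in $[0,kG]$ and has expectation at least $\eta kG/5$.
So it is at least $2s = \eta kG/10$ with probability at least $\eta/10$.
By \eqref{eq:null}, the second probability is at most $e^{-2L} \leq \eta/50$.
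Thus $p \geq 3\eta/50$, contradicting \eqref{eq:p-upper}.
\end{proof}

\subsection{Proof of the lower bounds in Theorem~\ref{thm:main}}
\label{sec:lower-proof}

A mechanism for a grid restricts to one for any smaller grid.
Passing to the largest side length of the form $5^k$ does not increase the maximum error, and increases the mean squared error by a factor of at most $5^d$.
So we may assume $n = 5^k$.

Let $\lambda$ be the minimum on the right of \eqref{eq:L}, and take $m := \lfloor \lambda/\eps \rfloor$.
If $n_0$ is large and $\delta_0$ is small, then $\lambda \geq 1 + \log(50/\eta)$.
As $\eps \leq 1$, we have $\lambda - 1 < L \leq \lambda$.
Hence \eqref{eq:L} holds and $L \asymp \Lambda$, so that in Lemma~\ref{lem:bends}
\[
\tau \asymp \frac{(\log n)^{d-1/2}\sqrt{\Lambda}}{\eps}.
\]
Use the midrange rule, apply \eqref{eq:l1} to $Z(\cdot,y)$, and average over $y$:
\[
\EE\,\|Z\|_\infty \geq \frac{k}{10}\cdot\frac{\tau}{2}\cdot\EE\,\rho(Z) \geq \frac{\eta k\tau}{80} \gtrsim \frac{(\log n)^{d+1/2}\sqrt{\Lambda}}{\eps}.
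\]
Using instead the mean rule and \eqref{eq:l2},
\[
n^{-d}\,\EE\,\|Z\|_2^2 \geq \frac{k}{30}\cdot\frac{\tau^2}{4}\cdot\EE\,\rho(Z) \gtrsim \frac{(\log n)^{2d}\Lambda}{\eps^2}.
\]
The worst database has at least the error of the random one, so both lower bounds follow. \qed

\medskip

We record for later that $m \leq (\log n)/\eps$.
Every database used above, including those between $x$ and $x + me_u$, therefore has at most $50n^{d+1}/(\eta\eps)$ points.

\section{Optimality of the lower bounds}
\label{sec:upper}

Under approximate privacy the bounds of Section~\ref{sec:lower} match the Gaussian tree mechanism.
Under pure privacy they fall short of the Laplace tree mechanism by a factor of $(\log n)^{(d-1)/2}$.
We now show that this factor can be removed from the mechanism.

Our second main result, which we prove at the end of the section, describes what happens when the database is small.
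Let $\opt_\infty^{N}(n,\eps)$ be defined like $\opt_\infty(n,\eps,0)$, but with only databases of at most $N$ points allowed as inputs.

\begin{theorem}\label{thm:sparse}
For $n$ sufficiently large in terms of $d$, $0 < \eps \leq 1$ and $N \geq (\log n)/\eps$,
\[
\opt_\infty^N(n,\eps) \asymp \frac{\log n + \big(\log\min\{n, \eps N\}\big)^{d+1}}{\eps}.
\]
\end{theorem}

\subsection{Gaussian accuracy with pure privacy}

The next lemma applies to any family of linear queries, so we state it in general.
It says that pure privacy costs no more than Gaussian noise does when $\delta$ is inverse polynomial in the size of the universe.

\begin{lemma}\label{lem:pure}
Let $B \in \RR^{Q \times p}$ have rows of $\ell^2$ norm at most $\beta$, and let $C \in \RR^{p \times U}$ have columns $c_u$ of $\ell^2$ norm at most $\Delta$, where $\Delta > 0$.
For $\eps > 0$, let
\[
\sigma := \frac{\Delta\sqrt{10\log(2pU)}}{\eps}.
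\]
There is a random vector $z \in \RR^p$ such that $x \mapsto B(Cx + z)$ is $(\eps,0)$-differentially private and, with absolute implied constants,
\[
\max_q \EE\,(Bz)_q^2 \lesssim \beta^2\sigma^2, \qquad \EE\,\|Bz\|_\infty \lesssim \beta\sigma\sqrt{\log(2Q)}.
\]
\end{lemma}

\noindent
The noise interpolates between a Gaussian and the $K$-norm noise of Hardt and Talwar \cite{HT10}: its negative log-density is a Moreau envelope of theirs.
Inequality \eqref{eq:subg} below is an instance of the known fact that the gradient of a smooth log-density is subgaussian \cite{Neg22}.

\begin{proof}
Let $P := \{\xi \in \RR^p : |\langle c_u, \xi\rangle| \leq \eps \text{ for all } u\}$ and
\[
\varphi(z) := \max_{\xi \in P}\Big(\langle z, \xi\rangle - \frac{\sigma^2}{2}\|\xi\|_2^2\Big).
\]
The maximizer $\xi(z)$ is the Euclidean projection of $z/\sigma^2$ onto $P$.
The function $\varphi$ is convex and non-negative, and $\varphi(0) = 0$.
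Write $S := 2pU$.
Since $P$ contains the ball of radius $\eps/\Delta$,
\begin{equation}\label{eq:growth}
\varphi(z) \geq \frac{\eps}{\Delta}\|z\|_2 - 5\log S.
\end{equation}
So we may let $z$ have density proportional to $e^{-\varphi}$.
The definition of $P$ gives $|\varphi(z + c_u) - \varphi(z)| \leq \eps$ for all $z$ and $u$.
Thus the densities of $Cx + z$ for neighboring databases differ by a factor of at most $e^\eps$, which proves privacy.

By strong concavity, every $\xi \in P$ satisfies
\[
\langle z,\xi\rangle - \frac{\sigma^2}{2}\|\xi\|_2^2 \leq \varphi(z) - \frac{\sigma^2}{2}\|\xi - \xi(z)\|_2^2.
\]
Add $\langle a,\xi\rangle$ to both sides and maximize over $\xi$.
For every $a \in \RR^p$, this gives
\[
\varphi(z + a) \leq \varphi(z) + \langle a, \xi(z)\rangle + \frac{\|a\|_2^2}{2\sigma^2}.
\]
Translation invariance of Lebesgue measure gives $\EE\,e^{\varphi(z) - \varphi(z+a)} = 1$, and so
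\begin{equation}\label{eq:subg}
\EE\,e^{-\langle a,\xi(z)\rangle} \leq e^{\|a\|_2^2/(2\sigma^2)} \qquad \text{for all } a \in \RR^p.
\end{equation}
In other words, $\zeta := \sigma^2\xi(z)$ is subgaussian with variance parameter $\sigma^2$ in every direction.
The two claimed error bounds therefore hold with $\zeta$ in place of $z$.

Let $E$ be the event that $z \neq \zeta$.
On $E$ we have $z/\sigma^2 \notin P$, so its projection lies on the boundary of $P$, and $|\langle c_u,\xi(z)\rangle| = \eps$ for some $u$.
By \eqref{eq:subg} and a union bound,
\[
\PP[E] \leq 2U\exp\Big(-\frac{\eps^2\sigma^2}{2\Delta^2}\Big) = 2US^{-5} \leq S^{-4}.
\]
It remains to bound the contribution of $E$.
Convexity gives $\varphi(z/2) \leq \varphi(z)/2$, so
\[
\EE\,e^{\varphi(z)/2} = \frac{\int e^{-\varphi(z)/2}\,dz}{\int e^{-\varphi(z)}\,dz} \leq \frac{\int e^{-\varphi(z/2)}\,dz}{\int e^{-\varphi(z)}\,dz} = 2^p.
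\]
Hence $\EE\,\varphi(z)^4 \lesssim p^4$, and \eqref{eq:growth} yields $\EE\,\|z\|_2^4 \lesssim (\Delta S/\eps)^4$.
By Cauchy--Schwarz,
\[
\EE\big[\|z\|_2^2\,\one_E\big] \lesssim (\Delta/\eps)^2 \leq \sigma^2.
\]
Since $|(Bz)_q| \leq |(B\zeta)_q| + \beta\|z\|_2\one_E$ for every $q$, the lemma follows.
\end{proof}

\subsection{Proof of the upper bounds in Theorem~\ref{thm:main}}

Let $\ell := \lceil \log_2 n\rceil$, and consider the dyadic subintervals of $[2^\ell]$.
Each point lies in $\ell + 1$ of them, and each initial segment is a disjoint union of at most $\ell + 1$ of them.
Let $C$ map a database to its counts on products of dyadic intervals, and let $B$ assemble the range counts from these.
Then $A = BC$, with
\[
Q = U = n^d, \qquad p \leq (4n)^d, \qquad \beta = \Delta = (\ell+1)^{d/2}.
\]
For every $n \geq 2$, Lemma~\ref{lem:pure} now gives
\begin{equation}\label{eq:pure}
\opt_\infty(n,\eps,0) \lesssim \frac{(\log n)^{d+1}}{\eps}, \qquad \opt_2(n,\eps,0) \lesssim \frac{(\log n)^{d+1/2}}{\eps}.
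\end{equation}
A pure mechanism is also $(\eps,\delta)$-differentially private, so this covers the case $\Lambda = \log n$.

If instead $\Lambda = \log(\eps/\delta)$, take $z$ Gaussian with covariance $\sigma^2$ times the identity, where $\sigma := \Delta\sqrt{8\Lambda}/\eps$.
For $\delta_0 \leq 1/e$, the mechanism $B(Cx+z)$ is $(\eps,\delta)$-differentially private.
This is standard, and we include the computation in Appendix~\ref{app:gauss}.
Each coordinate of $Bz$ is Gaussian with variance at most $\beta^2\sigma^2$.
So the root mean squared error is at most $\beta\sigma$, and the expected maximum error is $O(\beta\sigma\sqrt{\log n})$, as required. \qed

\subsection{Proof of Theorem~\ref{thm:sparse}}

\paragraph{Lower bound.}
Restrict to the grid of side $n' := \lfloor\min\{n, (\eta\eps N/50)^{1/(d+1)}\}\rfloor$.
Since $\eps N \geq \log n$ and $n$ is large, we have $n' \geq n_0$ and $\log n' \gtrsim \log\min\{n,\eps N\}$.
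On this grid, the argument of Section~\ref{sec:lower-proof} uses only databases of at most $N$ points.
It gives the second term of the bound.

The first term comes from the usual packing argument.
Let $m := \lfloor (\log n)/(2\eps)\rfloor \leq N$, and for $a \in [n]$ let $x^{(a)}$ consist of $m$ points at $(a,1,\dots,1)$.
The sets $E_a := \{o : \|o - Ax^{(a)}\|_\infty < m/2\}$ are disjoint.
If $\cM$ had expected error at most $m/4$, then $\PP[\cM(x^{(a)}) \in E_a] \geq 1/2$ for every $a$.
Privacy would give $\PP[\cM(0) \in E_a] \geq e^{-\eps m}/2 \geq 1/(2\sqrt{n})$ for every $a$, which is impossible for $n > 4$.

\paragraph{Upper bound.}
If $\eps N \geq n$, use \eqref{eq:pure}.
Otherwise we first shrink the grid by the private partition method of \cite{DNRR15}.
Let $\eps' := \eps/(2d)$, $r := 12(\log n)/\eps'$ and $t := 1/\eps + 2r$.

Cut each axis into segments from left to right, as follows.
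When a segment starts at $a$, draw a threshold equal to $t$ plus Laplace noise of scale $2/\eps'$.
For $b = a, a+1, \dots$, count the points whose coordinate on this axis lies in $[a,b]$, and add fresh Laplace noise of scale $4/\eps'$.
End the segment at the first $b$ for which the result reaches the threshold, or at $n$ if there is none.

One such scan is the AboveThreshold algorithm for queries of sensitivity one, which is $(\eps',0)$-differentially private \cite[Theorem 3.23]{DR14}.
The probability of a given partition of the axis is a product with one factor for each segment, and a new point affects only the factor of the segment containing it.
So the whole partition of one axis is $(\eps',0)$-differentially private.

Now replace each coordinate of each point by the index of its segment, and run the mechanism of \eqref{eq:pure} on this smaller grid with parameter $\eps/2$.
To answer $q$, round each $q_i$ down to the right end of a segment, answering $0$ if this is impossible, and truncate the answer to $[0,N]$.
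By composition, the result is $(\eps,0)$-differentially private.

With probability at least $1 - 2d/n^2$, all of the at most $2dn$ Laplace variables have absolute value at most $r$.
In that case every segment but the last on each axis contains at least $1/\eps$ points, so the new grid has side at most $\eps N + 1$.
Also, every proper initial part of a segment contains at most $t + 2r$ points, so rounding changes each count by at most $d(t+2r) \lesssim (\log n)/\eps$.
Together with \eqref{eq:pure}, this gives the claimed error.
The remaining event contributes at most $2dN/n^2 \lesssim 1/\eps$ to the expectation. \qed

\subsection{Remaining questions}

We have not tried to optimize the dependence of the constants on $d$, and we have not studied how to sample the noise of Lemma~\ref{lem:pure} efficiently without losing purity.
We also leave open the analog of Theorem~\ref{thm:sparse} for $\delta > 0$.
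Our lower bound still applies on the subgrid of side $n'$, but the packing argument fails, and the term $\log n$ should then be replaced by something smaller.

\begin{problem}
Find the order of the optimal maximum error under $(\eps,\delta)$-differential privacy for databases of at most $N$ points, when $n$ is superpolynomial in $\eps N$.
\end{problem}

\appendix

\section{Calibration of Gaussian noise}
\label{app:gauss}

Let $0 < \eps \leq 1$ and $0 < \delta \leq \eps/e$.
Consider two Gaussian laws $P_1, P_0$ with covariance $\sigma^2$ times the identity, whose means are at distance $\mu\sigma$, where
\[
0 < \mu \leq \frac{\eps}{\sqrt{8\log(\eps/\delta)}} \leq \eps.
\]
Under $P_1$, the log-likelihood ratio $X$ of $P_1$ to $P_0$ has the law of $\mu^2/2 + \mu g$, with $g$ standard Gaussian.
We have $\mu^2/2 \leq \eps/2$, and $\EE\,(g - s)_+ \leq e^{-s^2/2}$ for $s \geq 0$.
So, for every event $E$,
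\[
P_1(E) - e^\eps P_0(E) \leq \EE\,(1 - e^{\eps - X})_+ \leq \EE\,(X - \eps)_+ \leq \mu\exp\Big(-\frac{\eps^2}{8\mu^2}\Big) \leq \eps\cdot\frac{\delta}{\eps} = \delta.
\]
For neighboring databases the means of $Cx + z$ differ by a column of $C$, so $\mu \leq \Delta/\sigma$.
The choice $\sigma = \Delta\sqrt{8\log(\eps/\delta)}/\eps$ therefore gives $(\eps,\delta)$-differential privacy.

\end{document}
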